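\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Hm}{\mathbb H^m}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\conv}{\operatorname{conv}}

\title{Asymptotically optimal packings of large balls\\ in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, the Bowen--Radin density of radius-$R$ ball packings in hyperbolic space converges as $R\to\infty$ to the optimal density of invariant horoball packings. In dimension three the limit is $0.853276\ldots$, so the upper bound of B\"or\"oczky and Florian is best possible for balls of finite radius. The proof cuts a horoball packing along sparse hyperplanes, reassembles the pieces into balls, and closes up the result by a measurable form of the canonical completion of Haglund and Wise.
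\end{abstract}

\section{Introduction}

For a real $R>0$, a subset of a metric space is called an \emph{$R$-packing} if its points are at pairwise distances at least $2R$. The sphere packing problem asks how large a share of the space can be taken by the radius-$R$ balls centred at such a set.

In the Euclidean space $\mathbb R^m$ the answer does not depend on $R$. For large $m$, the covering bound $2^{-m}$ was improved by a factor of order $m\ln m$ by Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}, and by a factor of order $m^2$ by Klartag~\cite{Kl}.

The hyperbolic space $\Hm$ has no dilations, so the radius becomes a true parameter. Moreover, averages over growing regions are dominated by the boundary and do not give a satisfactory notion of density. Bowen and Radin~\cite{BR} overcame this by considering random $R$-packings whose law is invariant under isometries. Their \emph{packing density} $D_R(\Hm)$ is the largest possible probability that a given point is covered. They determined $D_R(\mathbb H^2)$ for an unbounded sequence of radii, and Bowen~\cite{Bow} showed that this function of $R$ is continuous. Bowen, Michelen and Perkins~\cite{BMP} note that continuity is open for $m\ge3$.

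The classical upper bound on $D_R(\Hm)$ is B\"or\"oczky's simplex bound~\cite{Bo}; see \cite[Lemma~4]{GKLP} for its validity in the Bowen--Radin setting. For $m=3$ it is due to B\"or\"oczky and Florian~\cite{BF}, and it implies that
\begin{equation}\label{eq:BF}
D_R(\mathbb H^3)\le \frac{\sqrt3}{2v_3}=0.853276\ldots\qquad\text{for every }R>0,
\end{equation}
where $v_3$ is the volume of the regular ideal tetrahedron. Cohn and Zhao~\cite{CZ} proved that $D_R(\Hm)\le 2^{-(0.599+o(1))m}$ as $m\to\infty$, and Wackenhuth~\cite{Wa} established the linear programming bound that they conjectured. The bound \eqref{eq:BF} and the bound of Cohn and Zhao do not depend on the radius.

In the other direction, Gil Fern\'andez, Kim, Liu and Pikhurko~\cite{GKLP} proved that, for every $\varepsilon>0$, all large $m$ and all $R$,
\begin{equation}\label{eq:GKLP}
D_R(\Hm)\ge(1-\varepsilon)\,m\ln\big(\sqrt m\cosh 2R\big)\,\frac{\mu(B_R)}{\mu(B_{2R})},
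\end{equation}
where $\mu(B_r)$ is the volume of an $r$-ball. For fixed $m$, the right-hand side has order $Re^{-(m-1)R}$ as $R\to\infty$.

Much denser packings are known for \emph{horoballs}, the limits of balls of growing radius. Let $D_\infty(\Hm)$ be the optimal density of an invariant random horoball packing. It is positive, as the cusps of any non-compact hyperbolic manifold of finite volume show. The horoballs at the vertices of the tiling of $\mathbb H^3$ by regular ideal tetrahedra have exactly the density in~\eqref{eq:BF}, and Kozma and Szirmai~\cite{KS4,KS5} found periodic examples of density above $0.716$ in $\mathbb H^4$ and above $0.594$ in $\mathbb H^5$.

These examples do not directly give packings of finite balls. A horoball has infinite volume, so there is no invariant way to place one ball in each horoball. Also, for $m\ge3$ the underlying lattices cannot be deformed through lattices. Our main result is that, nevertheless, large balls pack as well as horoballs.

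\begin{theorem}\label{th:main}
For every $m\ge2$ there is $C_m$ such that, for all $R\ge2$,
\begin{equation}\label{eq:main}
D_R(\Hm)\ge\Big(1-C_m\frac{\ln R}{R}\Big)D_\infty(\Hm).
\end{equation}
Moreover, $\lim_{R\to\infty}D_R(\Hm)=D_\infty(\Hm)$.
\end{theorem}

Thus, in each dimension, \eqref{eq:main} is optimal up to a factor $1+o(1)$ as $R\to\infty$. It exceeds \eqref{eq:GKLP} by a factor of order $e^{(m-1)R}/R$. For $m=2$ the limit was already known from~\cite{BR}. For all large $R$ we obtain $D_R(\mathbb H^4)>0.716$ and $D_R(\mathbb H^5)>0.594$. Combining \eqref{eq:BF} and \eqref{eq:main} with the tetrahedral horoball packing, we get an asymptotic solution of the three-dimensional problem.

\begin{corollary}
We have $D_R(\mathbb H^3)=\frac{\sqrt3}{2v_3}-O\big(\frac{\ln R}{R}\big)$ as $R\to\infty$. In particular, $\sup_{R<\infty}D_R(\mathbb H^3)=0.853276\ldots$.
\end{corollary}

We do not estimate $C_m$, and Theorem~\ref{th:main} says nothing about fixed $R$ with $m\to\infty$. It establishes continuity at $R=\infty$ only, and the packings that we construct need not be periodic.

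The proof uses two tools that come from earlier work. Lemma~\ref{lm:complete} is a measurable form of the canonical completion of Haglund and Wise~\cite{HW}, which goes back to an argument of Scott~\cite{Sc}. We apply it to arithmetic hyperplanes, following Bergeron, Haglund and Wise~\cite{BHW}. The size of the completion was exploited before by Bou-Rabee, Hagen and Patel~\cite{BHP}. Lemma~\ref{lm:glue} is a geometric version of the unimodular Galton--Watson tree~\cite{AL}; random gluings along hyperplanes also appear in~\cite{A+}. Completion wastes a large constant factor in volume. The main new point is to organise the construction so that only a thin part of the packing has to be completed.

\medskip\noindent\textbf{Organisation of the paper.} Section~\ref{se:H} fixes the notation. Section~\ref{se:D} defines the densities and proves the easy inequality between them. The two tools are developed in Section~\ref{se:tools}, and some geometric estimates in Section~\ref{se:est}. Section~\ref{se:proof} contains the proof of Theorem~\ref{th:main}. Throughout, $m\ge2$ is fixed, $n:=m-1$, and implied constants depend on $m$ only.

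\section{Hyperbolic space}\label{se:H}

We refer to Ratcliffe~\cite{Ra} for background. Let $d$, $\mu$ and $G$ be the metric, the volume and the group of orientation-preserving isometries of $\Hm$. Balls and horoballs are open, and half-spaces are closed unless we say otherwise. If $h$ is a half-space, then $\bar h$ is the other half-space bounded by $\partial h$. We write $A^{+r}$ for the set of points at distance at most $r$ from $A$. It is convex if $A$ is.

In the hyperboloid model, with Lorentzian form $\langle\cdot,\cdot\rangle$ and origin $o=(0,\dots,0,1)$, the horoballs are the sets $\{x:-\langle x,v\rangle<1\}$ with $v$ a future null vector. Up to scaling, the only invariant Radon measure on horoballs is
\[
\dd u:=\frac{n}{|S^n|}\,\frac{\dd v_1\cdots\dd v_m}{v_{m+1}},
\]
where $|S^n|$ is the area of the unit sphere. The horoballs containing $o$ have measure~$1$.

In the upper half-space model we write $p=(x,t)$ with $x\in\mathbb R^n$ and $t>0$, and $|p|$ is the Euclidean norm. For $r>0$ we have
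\begin{equation}\label{eq:dist}
\cosh d\big(p,(0,r)\big)=\frac{|p|^2+r^2}{2rt},\qquad
\sinh d\big(p,\{q:|q|=r\}\big)=\frac{\big||p|^2-r^2\big|}{2rt}.
\end{equation}

A \emph{cap} is a pair $(k,u)$, where $k$ is a half-space and $u$ is a horoball whose base point is not in the ideal boundary of $k$. Each cap has \emph{standard coordinates}, in which
\[
u=\{t>1\},\qquad k=\{|p|\le\rho\}.
\]
We call $\rho$ the \emph{size} of the cap. It is the maximal height of a point of $k$, so $k$ meets $u$ exactly when $\rho>1$. A cap is determined by $\rho$ and the upward unit vector $\xi$ at $(0,1)$.

For fixed $k$, a cap is also determined by $\rho$ and the point $z=(0,\rho)\in\partial k$. In the hyperboloid model, $v=(z+e)/\rho$, where $e$ is the outward unit normal of $k$. Similarly, a point $c\notin k$ is determined by its projection $z\in\partial k$ and by $\ell=d(c,k)$. With $\dd z$ denoting the volume on $\partial k$, a change of variables gives
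\begin{equation}\label{eq:fermi}
\dd u=\frac n{|S^n|}\,\rho^{-n-1}\dd\rho\dd z,\qquad \dd\mu(c)=\cosh^n\!\ell\dd\ell\dd z.
\end{equation}

Finally, a segment $[a,b]$ determines two disjoint half-spaces, bounded by the hyperplanes orthogonal to it at $a$ and at $b$. A hyperplane \emph{blocks} $[a,b]$ if it separates these half-spaces and is at positive distance from both. This is an open condition. A hyperplane that blocks a subsegment also blocks the whole segment.

\section{The Bowen--Radin density and its horoball version}\label{se:D}

The word \emph{invariant} refers to $G$ unless another group is named. The \emph{intensity} of a random countable set $X$ is the measure $E\mapsto\mathbb E|X\cap E|$. All our objects lie in standard Borel spaces, and we omit routine checks of measurability.

The \emph{density} of an invariant random $R$-packing is the probability that one of its $R$-balls contains $o$. If the intensity is $\lambda\mu$, then the density is $\lambda\mu(B_R)$. We let $D_R(\Hm)$ be the supremum of these densities.

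The definition in~\cite{BR} also asks that the law be ergodic and that every point be within distance $2R$ of the packing. Ergodicity can be dropped by \cite[Lemma~3]{GKLP}. The second condition does not affect the supremum either. Indeed, take independent Poisson processes $P_1,P_2,\dots$ of intensity $\mu$. At step $j$, add those points of $P_j$ that are at distance at least $2R$ from the current packing and from the rest of $P_j$. A small ball at distance more than $2R$ from the current packing receives a point with a fixed positive probability. Hence, almost surely, no ball from a countable base stays that far away forever.

Likewise, $D_\infty(\Hm)$ is the supremum of the probability that $o$ is covered, over all invariant random families of disjoint horoballs. If this probability is $\delta$, then the family has intensity $\delta\dd u$.

\begin{lemma}\label{lm:upper}
We have $\limsup_{R\to\infty}D_R(\Hm)\le D_\infty(\Hm)$.
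\end{lemma}

\begin{proof}
Encode the $R$-ball centred at $c$ by $v=c/\cosh R\in\mathbb R^{m+1}$, so that it equals $\{x:-\langle x,v\rangle<1\}$. Two such balls are disjoint exactly when $\langle v-v',v-v'\rangle\ge4\tanh^2R$. Two horoballs are disjoint exactly when $\langle v-v',v-v'\rangle\ge4$. For $R\ge1$, packings thus become $1$-separated subsets of $\mathbb R^{m+1}$, and these form a compact space under local convergence.

Take invariant packings with $R\to\infty$ whose densities tend to the upper limit $\delta$, and pass to a weak limit. After deleting the zero vector, if present, we obtain an invariant random horoball packing.

An $R$-ball contains $o$ exactly when $v_{m+1}<1$. If $v_{m+1}<\varepsilon<1/2$, then $d(o,c)<R+\ln(2\varepsilon)$. The packing has such a point with probability at most $(2\varepsilon)^n$, because $\mu(B_{R-r})\le e^{-nr}\mu(B_R)$. Having a point in the compact set $\{\langle v,v\rangle\le0,\ \varepsilon\le v_{m+1}\le1\}$ is a closed event. So in the limit it has probability at least $\delta-(2\varepsilon)^n$. The horoballs with $v_{m+1}=1$ form a null set, and we finish by letting $\varepsilon\to0$.
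\end{proof}

\section{Lower bounds via completion and gluing}\label{se:tools}

We start with a coloured hyperplane arrangement, constructed in the spirit of~\cite{BHW}.

\begin{lemma}\label{lm:arr}
There are a torsion-free cocompact lattice $\Gamma<G$, a locally finite $\Gamma$-invariant family $\C A$ of hyperplanes, a $\Gamma$-invariant colouring of $\C A$ with finitely many colours, and a graph on the colours, such that:
\begin{enumerate}
\item[(a)] every segment of length $1$ is blocked by a member of $\C A$;
\item[(b)] distinct members of $\C A$ at distance at most $1$ have different colours, and they intersect if and only if their colours are adjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof we model $\Hm$ on the form $q=x_1^2+\dots+x_m^2-\sqrt2\,x_{m+1}^2$, whose Galois conjugate is positive definite. The elements of $G$ with entries in $\C O=\mathbb Z[\sqrt2]$ form a cocompact lattice $\Gamma_0$; see~\cite{Bor}.

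The hyperplanes $v^\perp$ with $v\in\C O^{m+1}$ and $q(v)>0$ are dense among all hyperplanes, so every unit segment is blocked by one of them. The space of unit segments is compact modulo $\Gamma_0$. Hence finitely many $\Gamma_0$-orbits of such hyperplanes suffice for (a). Let $\C A$ be their union.

Choosing one integral normal vector for each orbit gives every $H\in\C A$ a normal $v_H\in\C O^{m+1}$, defined up to sign, with only finitely many values of $q(v_H)$. The conjugates of the $v_H$ are therefore bounded. If $H$ meets a given compact set, then $v_H$ is bounded as well. Thus $\C A$ is locally finite.

For $H,H'\in\C A$ put $\Phi=q(v_H)q(v_{H'})-\langle v_H,v_{H'}\rangle^2\in\C O$, where the bilinear form is that of $q$. If $H\ne H'$, then the conjugate of $\Phi$ is positive, so $\Phi\ne0$. Moreover, $H$ meets $H'$ exactly when $\Phi>0$. By cocompactness and local finiteness, $\Phi$ takes finitely many values on distinct pairs at distance at most $1$. Choose an integer $N_0\ge3$ such that these values and $0$ are pairwise incongruent modulo $N_0$.

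Colour $H$ by $\pm v_H\bmod N_0$. The residue of $\Phi$ depends only on the two colours, and it is $0$ if they are equal. Call two colours adjacent if this residue is that of a positive value from our finite list. Then (b) holds. Finally, let $\Gamma$ be the principal congruence subgroup of $\Gamma_0$ of level $N_0$, which is torsion-free.
\end{proof}

We fix such $\Gamma$ and $\C A$. Our first application is a sparse family of disjoint hyperplanes.

\begin{lemma}\label{lm:walls}
There is $\alpha>0$ such that for every $\eta\in(0,1]$ there is an invariant random family $\C H$ of hyperplanes, of non-zero intensity, with the following properties.
\begin{enumerate}
\item[(a)] Distinct members of $\C H$ are at distance at least $1$.
\item[(b)] The expected number of members within distance $10$ of $o$ is $O(\eta)$.
\item[(c)] A given segment of length $\ell\ge2$ is blocked by no member with probability $O(1/\ell+e^{-\alpha\eta\ell})$.
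\end{enumerate}
\end{lemma}

\begin{proof}
Let $\C H_0$ be a non-empty colour class of $\C A$. Take $g\Gamma$ uniformly from $G/\Gamma$, and keep each member of $g\C H_0$ independently with probability $\eta$. Properties (a) and (b) are clear.

Let $\varphi_t$ be the geodesic flow of $\Gamma\backslash\Hm$. Choose a smooth function $0\le f\le1$ on the unit tangent bundle, not identically zero, and supported on the vectors whose initial unit segment is blocked by $\C H_0$. The segment of length $\ell$ with initial vector $\xi$ is blocked by at least $\int_0^{\ell-1}f(\varphi_t\xi)\dd t$ members of $\C H_0$.

On a closed hyperbolic manifold, the covariance of $f$ and $f\circ\varphi_t$ under the Liouville measure decays exponentially~\cite{Mo}. So for uniform $\xi$ our integral has variance $O(\ell)$. By Chebyshev's inequality it is at least $\alpha\ell$ with probability $1-O(1/\ell)$, where $\alpha:=\frac14\,\mathbb Ef$. This gives (c).
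\end{proof}

The next lemma turns any invariant measure on convex sets into a packing, at the cost of a constant factor.

\begin{lemma}[Completion]\label{lm:complete}
Let $\nu\ne0$ be an invariant $\sigma$-finite measure on a standard Borel $G$-space $S$. Let $s\mapsto C(s)$ be an equivariant Borel map from $S$ to the non-empty open convex subsets of $\Hm$. Suppose that
\[
w:=\nu\{s:d(o,C(s))\le1\}<\infty.
\]
Then there are a number $Z>0$ with $Z=O(w)$ and an invariant random set $\Xi\subseteq S$ of intensity $\nu/Z$ such that the sets $C(s)$, $s\in\Xi$, are pairwise disjoint.
\end{lemma}

\begin{proof}
As in Sageev's construction~\cite{Sa}, an \emph{orientation} $y$ selects for every $H\in\C A$ an open half-space $y(H)$ bounded by $H$, in such a way that any two of them intersect and all but finitely many contain $o$. By local finiteness, the last condition does not depend on the point $o$. Each \emph{cell} $\tau$, that is, each component of $\Hm\setminus\bigcup\C A$, gives an orientation $y_\tau$. Let
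\[
Y:=\{(s,y): y(H)\cap C(s)\ne\emptyset\text{ for all }H\in\C A\},
\]
equipped with the product of $\nu$ and the counting measure.

\smallskip\noindent\emph{Step 1: the quotient $\Gamma\backslash Y$ has measure $O(w)$.}
Let $\C F$ be a family of pairwise intersecting closed convex sets, all but finitely many of which contain $o$. We show that some point is within distance $4$ of every member.

Let $F^*$ be a member farthest from $o$, and let $x$ be its point nearest to $o$. Given $F\in\C F$, let $p$ be its point nearest to $o$, and take $z\in F\cap F^*$. The angles $oxz$ and $opz$ are at least $\pi/2$. So there are $x',p'\in[o,z]$ within distance $\ln(1+\sqrt2)<1$ of $x$ and $p$ respectively; this is trivial if a triangle degenerates. Now $d(o,x')\ge d(o,p')-2$, and $[p',z]\subseteq F^{+1}$. Thus $d(x,F)\le4$.

Call $x$ an \emph{anchor} of $y$ if it is within distance $4$ of every $y(H)$. We have shown that anchors exist, and that if $(s,y)\in Y$ then $y$ has an anchor within distance $4$ of $C(s)$. Two anchors of $y$ are at distance less than $9$, since otherwise Lemma~\ref{lm:arr}(a) gives a hyperplane that separates them and is at distance more than $4$ from both. Also, only finitely many orientations have an anchor in a given bounded set.

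It follows that $\Gamma$ acts on orientations with finitely many orbits and with finite, hence trivial, stabilisers. Fix representatives $y_1,\dots,y_j$ of the orbits. Then $\Gamma\backslash Y$ has measure
\[
Z:=\sum_{i=1}^j\nu\{s:(s,y_i)\in Y\}>0.
\]
If $(s,y_i)\in Y$, then $C(s)$ meets a fixed ball. Covering this ball by unit balls and using the invariance of $\nu$, we get $Z=O(w)$.

\smallskip\noindent\emph{Step 2: an involution for each colour.}
Call $H$ \emph{flippable} for $y$ if reversing the choice at $H$ gives an orientation $y^H$. Two flippable hyperplanes $H,H'$ are at distance less than $1$. Indeed, otherwise some $H''\in\C A$ blocks their common perpendicular. Then $y(H'')$ misses an open side of $H$ or of $H'$, say of $H$. But one of $y$ and $y^H$ selects that side, a contradiction.

By Lemma~\ref{lm:arr}(b), $y$ has at most one flippable hyperplane of each colour, and flippable hyperplanes of adjacent colours intersect. For a colour $a$, define $\sigma_a(s,y):=(s,y^H)$ if $y$ has a flippable hyperplane $H$ of colour $a$ that meets $C(s)$, and $\sigma_a(s,y):=(s,y)$ otherwise. This is a measure-preserving involution of $Y$. It commutes with $\Gamma$, so it descends to $\Gamma\backslash Y$.

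Let $a$ and $b$ be adjacent colours, and let $H$ of colour $a$ be flippable for $y$. If $H'$ of colour $b$ is flippable for $y$, then it crosses $H$, so it is flippable for $y^H$ too. The converse holds by symmetry. Thus applying $\sigma_a$ does not change which hyperplane, if any, is flipped by $\sigma_b$, and vice versa. Hence $\sigma_a\sigma_b=\sigma_b\sigma_a$.

\smallskip\noindent\emph{Step 3: the packing.}
Give one cell $\tau_0$ a random state $\theta_{\tau_0}\in\Gamma\backslash Y$, chosen according to the normalised measure. Propagate it by the rule $\theta_{\tau'}=\sigma_a\theta_\tau$ whenever $\tau$ and $\tau'$ share a facet of colour $a$.

As $\Hm$ is simply connected, the consistency of this rule has to be checked only around faces of codimension two. A loop around such a face crosses each hyperplane through it twice. These hyperplanes have pairwise adjacent colours, so consistency follows from Step~2. Every $\theta_\tau$ has the same law, so the law of $(\theta_\tau)_\tau$ does not depend on $\tau_0$ and is $\Gamma$-invariant.

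Let $\Xi_0$ consist of those $s$ for which $\theta_\tau=\Gamma(s,y_\tau)$ for some cell $\tau$ meeting $C(s)$. This equality passes from $\tau$ to any neighbouring cell that meets $C(s)$, because the hyperplane between them is flippable and meets $C(s)$. Since $C(s)$ is open and convex, the equality holds for every cell meeting $C(s)$.

As $\Gamma$ acts freely on orientations, $\theta_\tau$ determines $s$. Thus each cell meets at most one of the sets $C(s)$ with $s\in\Xi_0$, and these sets are disjoint. If $E$ is a Borel set of elements $s$ with $C(s)\cap\tau\neq\emptyset$, then
\[
\mathbb E|\Xi_0\cap E|=\mathbb P\big[\theta_\tau\in\Gamma(E\times\{y_\tau\})\big]=\nu(E)/Z.
\]
So $\Xi_0$ is $\Gamma$-invariant and has intensity $\nu/Z$. Averaging the law of $g\Xi_0$ over $g\Gamma\in G/\Gamma$ gives the required $\Xi$.
\end{proof}

Now we turn to gluing. Fix $\varepsilon>0$. A \emph{tile} $s$ consists of the following data, on which $G$ acts:
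\begin{itemize}
\item a closed convex \emph{body} $V(s)$ with non-empty interior, whose boundary is a union of hyperplanes at pairwise distances at least $\varepsilon$;
\item a \emph{label} on each of these hyperplanes;
\item possibly some further marks.
\end{itemize}
A \emph{port} of $s$ is a pair $q=(h,L)$, where $h\supseteq V(s)$ is a half-space bounded by one of these hyperplanes and $L$ is its label. The \emph{opposite} port is $\bar q=(\bar h,L)$. A \emph{tiling} is a family of tiles whose bodies cover $\Hm$ and have disjoint interiors, such that two tiles sharing a hyperplane have opposite ports on it. The adjacency graph of a tiling is a tree.

\begin{lemma}[Gluing]\label{lm:glue}
Let $\nu$ be an invariant $\sigma$-finite measure on tiles. Suppose that the measure
\[
\pi(E):=\int|\{\text{ports of }s\text{ in }E\}|\dd\nu(s)
\]
is $\sigma$-finite and is preserved by $q\mapsto\bar q$. Then there is an invariant $\sigma$-finite measure $\hat\nu$ on tilings $\C T$ such that $\int|\C T\cap E|\dd\hat\nu=\nu(E)$ for every Borel set $E$ of tiles. Its total mass is $\nu\{s:o\in V(s)\}$.
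\end{lemma}

\begin{proof}
Disintegrate the measure on pairs (tile, one of its ports) over $\pi$. This gives, for $\pi$-almost every $q$, a probability measure $\kappa_q$ on tiles with port $q$. Start with a root tile distributed according to $\nu$. To every unmatched port $q$ attach an independent tile with law $\kappa_{\bar q}$, and repeat. The symmetry of $\pi$ ensures that this is defined almost everywhere.

The result covers $\Hm$, because consecutive hyperplanes crossed by a geodesic are at least $\varepsilon$ apart. We obtain a measure $\mathbb M$ on rooted tilings $(\C T,s)$. It is invariant, since $\nu$ is invariant and the disintegration is unique up to null sets.

The measure on rooted tilings with a distinguished port of the root can also be described as follows: choose $q$ according to $\pi$, and grow the two halves independently from $\kappa_q$ and $\kappa_{\bar q}$. This description is symmetric in the two halves. Therefore
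\begin{equation}\label{eq:mtp}
\int\sum_{s'\in\C T}F(\C T,s,s')\dd\mathbb M(\C T,s)=\int\sum_{s'\in\C T}F(\C T,s',s)\dd\mathbb M(\C T,s)
\end{equation}
for all Borel $F\ge0$ supported on adjacent pairs. Moving the root one step at a time along the path from $s$ to $s'$ extends \eqref{eq:mtp} to all Borel $F\ge0$.

For $x\in\Hm$, let $\hat\nu_x$ be obtained by restricting $\mathbb M$ to $\{x\in V(s)\}$ and forgetting the root. By invariance, $x$ lies in exactly one body for almost every tiling. So $\hat\nu_x$ is $\sigma$-finite, and \eqref{eq:mtp} gives
\[
\int\sum_{s\in\C T}f(\C T,s)\dd\hat\nu_x=\int f\dd\mathbb M\qquad\text{for all Borel }f\ge0.
\]
Taking $f=\mathbf 1_E(\C T)\,\mathbf 1[y\in V(s)]$ shows that $\hat\nu_x=\hat\nu_y$. Hence $\hat\nu:=\hat\nu_o$ is invariant. Taking $f=\mathbf 1_E(s)$ finishes the proof.
\end{proof}

\section{Various estimates}\label{se:est}

The first estimate will allow a ping-pong argument. Let $H$ be a hyperplane, and let $u$ be a horoball that meets $H$ and is not based on its ideal boundary. In coordinates where $u=\{t>1\}$ and $H=\{|p|=\rho\}$, define the \emph{territory}
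\[
P(u):=u\cup\big\{p:\big||p|-\rho\big|>2\big\}.
\]

\begin{lemma}\label{lm:terr}
For a fixed $H$, disjoint horoballs $u,u'$ as above have disjoint territories.
\end{lemma}

\begin{proof}
Let $\beta_u$ be the exponential of the signed distance to $u$. In the coordinates of $u$, the horoball $u'$ is a Euclidean ball of diameter $\theta\le1$ that touches $\{t=0\}$ at a point $x'$. We have
\[
\beta_u(p)=\frac1t,\qquad\beta_{u'}(p)=\frac{|p-x'|^2}{\theta t}.
\]
Since $u'$ meets $H$, we have $\big||x'|-\rho\big|\le1$. So every $p\in P(u)$ satisfies $|p-x'|>1$, and thus $\beta_u(p)<\beta_{u'}(p)$. By symmetry, the reverse inequality holds on $P(u')$.
\end{proof}

\begin{lemma}\label{lm:near}
Let $p=(x,t)$ and $H=\{|q|=\rho\}$. Suppose that $|p|\le\rho\le7$, or that $\rho\ge1$ and $\big||p|-\rho\big|\le3$. Then $d(p,H)<4$ if $t\ge1/3$, and $d(p,H)<7$ if $t\ge e^{-4}$.
\end{lemma}

\begin{proof}
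In both cases \eqref{eq:dist} gives $\sinh d(p,H)\le8/t$. Also, $24<\sinh4$ and $8e^4<\sinh7$.
\end{proof}

\begin{lemma}\label{lm:proj}
Let $M=\{|q|=r\}$ with $r\ge1$. Suppose that every point $p=(x,t)$ of a set $A$ satisfies $t\ge1$ or $\big||p|-r\big|\ge1$. Then the convex hull of $A$ meets $M$ only at heights at least $1/3$.
\end{lemma}

\begin{proof}
Let $p^*$ be the orthogonal projection of $p\in A$ to $M$, let $t^*$ be its height, and let $z=(0,r)$. From $\cosh d(p,z)=\cosh d(p,p^*)\cosh d(p^*,z)$ and \eqref{eq:dist} we get
\[
t^*=\frac{r\sqrt{(|p|^2-r^2)^2+4r^2t^2}}{|p|^2+r^2}.
\]
If $b:=\big||p|-r\big|\ge1$, then $t^*\ge rb/(|p|+r)\ge rb/(2r+b)\ge1/3$. Otherwise $t\ge1$ and $|p|\le2r$, so $t^*\ge2/5$.

Thus $A$ projects into $M\cap\{t\ge1/3\}$, which is a closed ball of $M$. The preimage of this ball under the projection is convex, as one sees in the Klein model with $M$ passing through the centre. The lemma follows.
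\end{proof}

We will also use the volume estimate
\begin{equation}\label{eq:vol}
\mu(B_R)=|S^n|\int_0^R\sinh^n\!\ell\dd\ell=\big(1+O(e^{-R})\big)\,\frac{|S^n|\,e^{nR}}{n2^n}.
\end{equation}

\section{Proof of Theorem~\ref{th:main}}\label{se:proof}

By Lemma~\ref{lm:upper}, it is enough to prove \eqref{eq:main}. By increasing $C_m$, we may assume that $R$ is large in terms of $m$. Fix an invariant random horoball packing $\C U$ of density $\delta>0$. We will construct an invariant random $R$-packing of density at least $(1-O(\ln R/R))\,\delta$.

The plan is as follows. We cut $\C U$ along a sparse family of hyperplanes and pull the resulting regions apart. Between them we insert \emph{connectors}. When a horoball leaves a region, the connector continues it into a slightly smaller piece of a horoball in another region. The connectors also gather the outermost pieces around balls of radius $R$. Their volume is governed by the area of the cuts, so it is small, and we can afford to apply Lemma~\ref{lm:complete} to them. Finally, Lemma~\ref{lm:glue} puts the regions back.

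Let us give the details. Set
\[
\Lambda:=e^{R/2},\qquad \eta:=\frac{4\ln R}{\alpha R},\qquad a_0:=\frac{\delta n}{|S^n|},\qquad
\lambda:=\frac{a_0\,2^ne^{-nR}}{(1+e^{-R})^n}.
\]
By \eqref{eq:vol} and by the definition of $\lambda$,
\begin{equation}\label{eq:lambda}
\lambda\mu(B_R)=\big(1+O(e^{-R})\big)\delta,\qquad
\lambda\cosh^n(R-\ln\rho)\le a_0\rho^{-n}\quad\text{for }1\le\rho\le\Lambda.
\end{equation}

Let $\C H$ be given by Lemma~\ref{lm:walls}, independently of $\C U$, and write $\omega=(\C U,\C H)$. We call the members of $\C H$ \emph{walls}, and the half-spaces that they bound \emph{sides}. Almost surely, no horoball of $\C U$ is based on the ideal boundary of a wall.

Consider a cap $(k,u)$, where $k$ is a side and $u$ is any horoball. Call it \emph{small} if its size lies in $(1,\Lambda]$. Call it \emph{nested} if it is small and $(k',u)$ is a small cap for some side $k'\supsetneq k$. The connectors are built from tiles of two kinds.

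\medskip\noindent\emph{Face tiles.} A \emph{face} is a pair $(\omega,h)$, where $h$ is a side. A horoball $u\in\C U$ is a \emph{hole} of this face if $(\bar h,u)$ is a nested cap. The hole is \emph{wide} if this cap has size greater than $7$. Each $u\in\C U$ for which $(h,u)$ is a small cap, of size $\rho$ say, is declared a \emph{plug} of the face independently with probability $\phi(\rho)$. The function $\phi$ will be chosen in Claim~\ref{cl:balance}.

The face tile records $\omega$, $h$ and the plugs. Its body $V$ is obtained from $\Hm$ by removing
\[
\{|p|<\rho-3\}\ \text{ for each wide hole }u,\qquad \{|p|>\rho+3\}\ \text{ for each plug }u.
\]
Here we use the size $\rho$ and the standard coordinates of the respective cap. The new boundary hyperplane gets the label $u$. Let $\nu_F$ be the intensity of the face tiles.

The closure of the set removed for $u$ lies in the territory $P(u)$ with respect to $\partial h$, and it misses $h$. By Lemma~\ref{lm:terr}, in the coordinates of a hole or plug $u$,
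\begin{equation}\label{eq:tube}
\begin{gathered}
\text{all other holes and plugs, and the closures of the sets removed}\\
\text{for them, lie in }\big\{t\le1,\ \big||p|-\rho\big|\le2\big\}.
\end{gathered}
\end{equation}
So $h\subseteq V$, and the removed sets are pairwise disjoint. By \eqref{eq:dist} and \eqref{eq:tube}, distinct boundary hyperplanes of $V$ are at distance at least $\operatorname{arsinh}(1/2)$.

\medskip\noindent\emph{Ball tiles.} Let $c\in\Hm$, and let $B$ be the $R$-ball centred at $c$. Let $\C K$ consist of the inclusion-maximal members of the family of sides $k$ with $d(c,k)\ge R/2$. Each side in this family lies in a member of $\C K$. Distinct members of $\C K$ are disjoint, and so they are at distance at least~$1$.

For $k\in\C K$, choose coordinates in which $c=(0,e^R)$ and $k=\{|p|\le\rho\}$, where $\rho=e^{R-d(c,k)}\le\Lambda$. Let $u_k:=\{t>1\}$. Then $B\subseteq u_k$, and $(k,u_k)$ is a cap of size $\rho$.

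The ball tile records $c$ and $\C H$. Its body is obtained by removing $\{|p|<\rho-3\}$ for each $k\in\C K$ with $\rho>7$. The new boundary hyperplane gets the label $u_k$. Let $\nu_B$ be the measure on ball tiles induced by the product of $\lambda\mu$ and the law of $\C H$.

\begin{claim}\label{cl:balance}
There is $\phi:(1,\Lambda]\to[0,1]$ such that $\nu_F+\nu_B$ satisfies the assumptions of Lemma~\ref{lm:glue}.
\end{claim}

\begin{proof}
By a \emph{socket} we mean the cap $(\bar h,u)$ of a wide hole, or a cap $(k,u_k)$ of size greater than $7$ in a ball tile. Sockets of the first kind are nested. Those of the second kind are not. Indeed, if $(k',u_k)$ is small and $k'\supsetneq k$, then all points of $k'$ have height at most $e^{R/2}$. So $d(c,k')\ge R/2$, contradicting the maximality of $k$.

Let $\Pi$ be the intensity of the pairs $(\C H,k)$, where $k$ is a side. Describe the caps with a given $k$ by the coordinates $(z,\rho)$ of Section~\ref{se:H}, and consider the measure
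\[
\Theta:=\Pi(\mathrm d\C H,\mathrm dk)\dd z\;a_0\rho^{-n-1}\dd\rho,\qquad\rho>1.
\]
By independence and \eqref{eq:fermi}, this is the intensity of the triples $(\C H,k,u)$ such that $u\in\C U$ and $(k,u)$ is a cap of size greater than $1$.

Thus the sockets of face tiles contribute the restriction of $\Theta$ to nested caps with $\rho>7$. The sockets of ball tiles contribute a measure supported on non-nested small caps. By \eqref{eq:fermi} and \eqref{eq:lambda}, this measure is at most
\[
\Pi(\mathrm d\C H,\mathrm dk)\dd z\;\lambda\cosh^n(R-\ln\rho)\,\frac{\mathrm d\rho}\rho\le\Theta.
\]
So all sockets together contribute at most $\Theta$.

Now forget $\C H$, and describe caps by $(\xi,\rho)$. Under $\Pi\dd z$, the outward unit normal of $k$ at $z$ is distributed according to a positive finite multiple of the Liouville measure $\mathrm d\xi$. The vector $\xi$ is obtained from this normal by the geodesic flow, which preserves $\mathrm d\xi$. Hence the image of $\Theta$ is $A\rho^{-n-1}\dd\rho\dd\xi$ for some constant $A>0$.

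The measure of the sockets is invariant. So it equals $g(\rho)\dd\rho\dd\xi$, where $0\le g(\rho)\le A\rho^{-n-1}$ and $g$ vanishes outside $(7,\Lambda]$. Define
\[
\phi(\rho):=g(\rho+6)\,\rho^{n+1}/A\le1.
\]
Then the caps $(h,u)$ of the plugs have measure $g(\rho+6)\dd\rho\dd\xi$. A socket with parameters $(\xi,\rho+6)$ and a plug with parameters $(\xi,\rho)$ produce opposite ports, both on the hyperplane $\{|p|=\rho+3\}$. Every port comes from a socket or a plug, so the claim follows.
\end{proof}

Let $\hat\nu$ be the measure on tilings given by Lemma~\ref{lm:glue}. We call these tilings \emph{connectors}. In a connector, every boundary hyperplane has a plug on one side and a socket on the other.

We assign \emph{parts} to the tiles. A ball tile has one part, namely $B\cap V$. A face tile has the part $u\cap V\cap\bar h$ for each hole or plug $u$. By \eqref{eq:tube}, in standard coordinates this part is
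\begin{equation}\label{eq:parts}
\begin{array}{ll}
u\cap\{\rho\le|p|\le\rho+3\}&\text{for a plug},\\[2pt]
u\cap\{\rho-3\le|p|\le\rho\}&\text{for a wide hole},\\[2pt]
u\cap\{|p|\le\rho\}&\text{for any other hole}.
\end{array}
\end{equation}
For a connector $\C T$, let $S(\C T)$ be the union of all its parts and of the hyperplanes $\partial h$ of all its face tiles. For a tile with body $V$, define the convex set
\[
K_V:=\begin{cases}(\partial h)^{+4}&\text{for a face tile},\\ B^{+4}&\text{for a ball tile}.\end{cases}
\]

\begin{claim}\label{cl:hull}
For every tile of $\C T$ we have $V\cap\conv S(\C T)\subseteq K_V$.
\end{claim}

\begin{proof}
Let $M$ be a boundary hyperplane of $V$, with label $u$. Use coordinates in which $u=\{t>1\}$ and $M=\{|p|=r\}$; here $4<r\le\Lambda$. We check that $S(\C T)$ satisfies the assumption of Lemma~\ref{lm:proj}, treating each of the two tiles adjacent to $M$ together with everything behind it.

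For a face tile we have $|r-\rho|=3$. The relevant portion of $S(\C T)$ consists of $\partial h=\{|p|=\rho\}$, the part contained in $u$, and subsets of $\{||p|-\rho|\le2\}$, by \eqref{eq:tube}. For a ball tile, it consists of a subset of $B\subseteq u$ and subsets of the other members of $\C K$. The latter are disjoint from $k=\{|p|\le r+3\}$. So the assumption holds in both cases.

By Lemma~\ref{lm:proj}, every point $p\in M\cap\conv S(\C T)$ has height $t\ge1/3$. If $V$ belongs to a face tile, then $p\in K_V$ by Lemma~\ref{lm:near}. If $V$ belongs to a ball tile, then
\[
\cosh d(p,c)=\frac{r^2+e^{2R}}{2e^Rt}\le3e^R,
\]
so $d(p,c)<R+2$, and again $p\in K_V$. Thus $\partial V\cap\conv S(\C T)\subseteq K_V$. By \eqref{eq:parts} and Lemma~\ref{lm:near}, the parts of our tile lie in $K_V$ too. Hence $V\cap S(\C T)\subseteq K_V$.

Let $J$ consist of the points of $\conv S(\C T)$ that lie in $K_V$ or outside $V$. Then $J\supseteq S(\C T)$. If $p,q\in J$, then $[p,q]\cap V$ is empty or is a segment whose ends belong to $\{p,q\}$ or to $\partial V$. These ends lie in $K_V$, and so does the segment. Thus $J$ is convex, and $J=\conv S(\C T)$.
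\end{proof}

Let $C(\C T)$ be the open $1$-neighbourhood of $\conv S(\C T)$. The next claim says that connectors are thin.

\begin{claim}\label{cl:thin}
We have $w:=\hat\nu\{\C T:d(o,C(\C T))\le1\}=O(\ln R/R)$.
\end{claim}

\begin{proof}
If $d(o,C(\C T))\le1$, then by Claim~\ref{cl:hull} some tile of $\C T$ satisfies $d(o,V\cap K_V)<3$. So $w$ is at most the $(\nu_F+\nu_B)$-measure of such tiles.

For a face tile this condition implies that $d(o,\partial h)\le7$. By Lemma~\ref{lm:walls}(b), face tiles contribute $O(\eta)$.

For a ball tile it implies that $d(o,c)\le R+7$, and these centres have $\lambda\mu$-measure $O(1)$. The centres with $d(o,c)<3R/4$ have measure $O(e^{-R/4})$. Fix $c$ with $3R/4\le d(o,c)\le R+7$, and let $a\in[c,o]$ be the point at distance $R/2$ from $c$. By Lemma~\ref{lm:walls}, outside an event of probability
\[
O\big(\eta+1/R+e^{-\alpha\eta R/4}\big)=O(\eta),
\]
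no wall is within distance $10$ of $o$, and some wall blocks $[a,o]$.

In that case $o$ lies in a side at distance at least $R/2$ from $c$, and hence in some $k\in\C K$. Take any $p\in B^{+4}$ with $d(o,p)<3$. Then $p\in k$ and $d(p,\partial k)>7$. In the standard coordinates of $(k,u_k)$, the point $p$ has height at least $e^{-4}$. By Lemma~\ref{lm:near}, we must have $\rho>7$ and $|p|<\rho-3$. So $p\notin V$, and the condition fails. Therefore ball tiles also contribute $O(\eta)$.
\end{proof}

By Lemma~\ref{lm:complete}, there is an invariant random set $\Xi$ of connectors with pairwise disjoint sets $C(\C T)$ and with intensity $\hat\nu/Z$, where
\begin{equation}\label{eq:Z}
Z=O(\ln R/R).
\end{equation}

Let $\C W$ consist of the hyperplanes $\partial h$ of all face tiles of all members of $\Xi$. Two of them that come from different connectors are at distance at least $2$. Two from the same connector are at distance at least $\ln(1+3/\Lambda)$, since each $\partial h$ is at least that far from the boundary of its tile.

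A \emph{region} of $\C W$, or of $\C H$, is the closure of a component of the complement of these hyperplanes. For $\C T\in\Xi$, the convex hull of $S(\C T)$ lies in $\bar h$ for each face tile of $\C T$, and it meets no other member of $\C W$. So there is a unique region $Q(\C T)$ of $\C W$ that contains $S(\C T)$ and lies in all these half-spaces~$\bar h$.

We apply Lemma~\ref{lm:glue} for the second time, to the following two kinds of tiles.
\begin{itemize}
\item The pairs $(\omega,N)$, where the body $N$ is a region of $\C H$, taken with their intensity. If a side $h\supseteq N$ bounds $N$, then $\partial h$ gets the label $(\omega,h)$.
\item The pairs $(\Xi,Q)$, where the body $Q$ is a region of $\C W$, taken with $Z$ times their intensity. Each boundary hyperplane of $Q$ comes from a face $(\omega,h)$. It gets the label $(\omega,h)$ if $Q\subseteq\bar h$, and a blank label if $Q\subseteq h$.
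\end{itemize}

The face tiles in $\Xi$ have intensity $\nu_F/Z$. So the ports $(h,(\omega,h))$ of tiles of the first kind and the ports $(\bar h,(\omega,h))$ of tiles of the second kind both correspond to the intensity of the faces. The blank ports give an invariant Radon measure on half-spaces. Such a measure is unique up to scaling, so it is preserved by $h\mapsto\bar h$.

Thus Lemma~\ref{lm:glue} applies and gives an invariant measure on tilings of total mass $1+Z$. Normalise it to a probability measure, and call the resulting random tiling \emph{final}.

A tile $(\Xi,Q)$ of the final tiling \emph{carries} the connectors $\C T\in\Xi$ with $Q(\C T)=Q$. Let $X$ be the set of centres of all ball tiles in all carried connectors. The centre of a ball tile of $\C T$ belongs to $S(\C T)\subseteq Q(\C T)$. Hence $X$ is invariant and has intensity
\begin{equation}\label{eq:X}
\frac1{1+Z}\cdot Z\cdot\frac{\lambda\mu}{Z}=\frac{\lambda\mu}{1+Z}.
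\end{equation}

\begin{claim}\label{cl:pack}
The balls $B$ of distinct ball tiles in carried connectors are disjoint. In particular, $X$ is an $R$-packing.
\end{claim}

\begin{proof}
The \emph{parts} of the final tiling are the parts of the carried connectors, together with the following sets. For each tile $(\omega,N)$ we take $u\cap N$ whenever $u\in\C U$ and $(h,u)$ is a small cap for some side $h\supseteq N$ bounding $N$. This $h$ is unique, because the base point of $u$ lies beyond at most one wall of $N$.

Call a point \emph{generic} if it lies on no boundary hyperplane of the final tiling or of a carried connector. Generic points are dense, and each of them lies in at most one part.

We give each part at most one \emph{predecessor}.
\begin{itemize}
\item The part of a ball tile has none.
\item The part of a plug is preceded by the part of the ball tile, or of the wide hole, whose socket is matched with this plug.
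\item A part $u\cap N$, with $h$ as above, is preceded by the part of $u$ in the face tile across $\partial h$, provided that $u$ is a plug of that tile.
\item The part of a hole $u$ of a face $(\omega,h)$ is preceded by $u\cap N$, where $(\omega,N)$ is the tile across $\partial h$, provided that this is a part.
\end{itemize}
It is enough to show that every generic $p\in B$ lies in a part whose chain of predecessors ends at the part $B\cap V$ of the ball tile of $B$. Indeed, a generic point common to two balls then determines the ball tile.

Follow the segment from the centre $c$ to $p$. If it stays in $V$, we are done. Otherwise it leaves $V$ through the hyperplane of a socket $(k,u)$. The whole segment lies in $B\subseteq u$, and it crosses no hyperplane twice. It first enters the part of a plug $u$ of some face $(\omega,h)$.

By \eqref{eq:parts}, it can leave this part only through $\partial h$. It then enters a tile $(\omega,N)$ with the same $\omega$. So it is in the part $u\cap N$, as $(h,u)$ is small.

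Suppose that it leaves $N$ through a wall $\partial h'$, where $h'\supseteq N$. Then $\overline{h'}\subsetneq h$ and $u$ meets $\partial h'$, so $(\overline{h'},u)$ is nested. Hence $u$ is a hole of the face $(\omega,h')$, and the segment enters the part of this hole in the connector across $\partial h'$.

If the hole is not wide, then by \eqref{eq:parts} the segment stays in this part. If it is wide, then the segment can leave only into the part of the matching plug, and the argument repeats. The sizes of successive plugs drop by at least $6$, so the process ends. At every step, the part that we leave is the predecessor of the part that we enter. This proves the claim.
\end{proof}

By Claim~\ref{cl:pack} together with \eqref{eq:lambda}, \eqref{eq:Z} and \eqref{eq:X},
\[
D_R(\Hm)\ge\frac{\lambda\mu(B_R)}{1+Z}\ge\Big(1-O\Big(\frac{\ln R}{R}\Big)\Big)\delta.
\]
The implied constant does not depend on $\C U$. Taking the supremum over $\C U$ gives \eqref{eq:main} and completes the proof of Theorem~\ref{th:main}.\qed

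\begin{thebibliography}{99}\small

\bibitem{A+} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants of locally symmetric spaces, II: exotic invariant random subgroups in rank one}, Int. Math. Res. Not. (2020).

\bibitem{AL} D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. 12 (2007), 1454--1508.

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

\bibitem{Bor} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.

\bibitem{Bo} K.~B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar. 32 (1978), 243--261.

\bibitem{BF} K.~B\"or\"oczky and A.~Florian, \emph{\"Uber die dichteste Kugelpackung im hyperbolischen Raum}, Acta Math. Acad. Sci. Hungar. 15 (1964), 237--245.

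\bibitem{BHP} K.~Bou-Rabee, M.~F.~Hagen and P.~Patel, \emph{Residual finiteness growths of virtually special groups}, arXiv:1402.6974.

\bibitem{Bow} L.~Bowen, \emph{Periodicity and circle packings of the hyperbolic plane}, Geom. Dedicata 102 (2003), 213--236.

\bibitem{BMP} L.~Bowen, M.~Michelen and W.~Perkins, \emph{A phase transition for the hard sphere model on the hyperbolic plane}, arXiv:2607.23873.

\bibitem{BR} L.~Bowen and C.~Radin, \emph{Densest packing of equal spheres in hyperbolic space}, Discrete Comput. Geom. 29 (2003), 23--39.

\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe, \emph{A new lower bound for sphere packing}, arXiv:2312.10026.

\bibitem{CZ} H.~Cohn and Y.~Zhao, \emph{Sphere packing bounds via spherical codes}, Duke Math. J. 163 (2014), 1965--2002.

\bibitem{GKLP} I.~Gil Fern\'andez, J.~Kim, H.~Liu and O.~Pikhurko, \emph{New lower bound on ball packing density in high-dimensional hyperbolic spaces}, arXiv:2405.07818.

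\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{Kl} B.~Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, arXiv:2504.05042.

\bibitem{KS4} R.~T.~Kozma and J.~Szirmai, \emph{New lower bound for the optimal ball packing density in hyperbolic 4-space}, arXiv:1401.6084.

\bibitem{KS5} R.~T.~Kozma and J.~Szirmai, \emph{New horoball packing density lower bound in hyperbolic 5-space}, arXiv:1809.05411.

\bibitem{Mo} C.~C.~Moore, \emph{Exponential decay of correlation coefficients for geodesic flows}, in: Group Representations, Ergodic Theory, Operator Algebras, and Mathematical Physics, Springer, 1987, 163--181.

\bibitem{Ra} J.~G.~Ratcliffe, \emph{Foundations of Hyperbolic Manifolds}, 3rd ed., Springer, 2019.

\bibitem{Sa} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995), 585--617.

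\bibitem{Sc} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.

\bibitem{Wa} M.~Wackenhuth, \emph{Bounds on hyperbolic sphere packings: on a conjecture by Cohn and Zhao}, C. R. Math. 364 (2026), 237--242.

\end{thebibliography}
\end{document}
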